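# Failure of cohomological rigidity for toric threefolds and of homotopy rigidity for toric manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct two smooth projective toric threefolds that have isomorphic integral cohomology rings but are not homotopy equivalent. This settles the cohomological rigidity problem in its last open dimension. We also construct two smooth projective toric threefolds that are homotopy equivalent but not homeomorphic. In every complex dimension $n\ge4$ we find a single homotopy type containing infinitely many pairwise non-homeomorphic smooth projective toric varieties. In particular, the cohomology ring of a toric manifold does not determine its Pontryagin classes, even up to finitely many possibilities.

## 1. Introduction

A *toric manifold* is a smooth complete complex toric variety. It is the quotient of a moment-angle complex $Z(K;(D^2,S^1))$ by a freely acting torus. Its integral cohomology ring is the Stanley–Reisner ring of $K$ modulo linear forms; see Bahri, Bendersky, Cohen and Gitler [BBCG, §3]. A central question of toric topology is how much of the manifold this ring remembers. Masuda and Suh [MS, Problems 1 and 5] asked:

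1. Are toric manifolds with isomorphic integral cohomology rings homeomorphic?
2. Are homotopy equivalent toric manifolds homeomorphic?
3. If two toric manifolds have isomorphic cohomology rings, does some isomorphism preserve their Pontryagin classes?

**Previous results.** All three answers are positive in complex dimension at most two [MS]. They are also positive for Bott manifolds [CHJ], for toric Fano manifolds of dimension at most four [HKM, C], and for threefolds over the cube [H] or over Pogorelov polytopes [BEMPP].

Fu, Gong, Ivanov and Li [FGIL] recently answered Question 1 negatively in every dimension $n\ge4$. They constructed pairs with isomorphic rings that are not homotopy equivalent, and they state that dimension three remains open. Their pairs do not decide Question 2. They do not decide Question 3 either, because their ring isomorphisms preserve Pontryagin classes.

**New results.** Dimensions of varieties are complex dimensions, and cohomology is integral unless stated otherwise.

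**Theorem A.**

(i) *There are two smooth projective toric threefolds of Picard number $20$ that have isomorphic cohomology rings and are not homotopy equivalent.*

(ii) *There are two smooth projective toric threefolds of Picard number $36$ that are homotopy equivalent and not homeomorphic.*

*In both cases, no isomorphism between the cohomology rings preserves $p_1$.*

**Theorem B.** *For every $n\ge4$ there are smooth projective toric $n$-folds $M_k$, $k\in\mathbb Z$, that are all homotopy equivalent and pairwise non-homeomorphic. For $k\ne l$, no isomorphism $H^*(M_k)\to H^*(M_l)$ preserves $p_1$. The fans of the $M_k$ have the same underlying simplicial complex, so all the $M_k$ are free torus quotients of one moment-angle manifold.*

Thus each of Questions 1–3 has a positive answer in dimension $n$ if and only if $n\le2$.

**Idea of the proof.** We construct a toric orbifold $Y$ with isolated singularities whose cubic intersection form has a linear factor. Solutions of a Pell equation give this form infinitely many integral automorphisms. Only the identity preserves the orbifold Pontryagin class. One of the other automorphisms exchanges two singular points, as far as cohomology can see. Resolving these two points in different ways gives Theorem A. Taking projective bundles along an infinite orbit of line bundles gives Theorem B.

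## 2. Weighted blow-ups

We use standard toric geometry [CLS]. Let $V$ be a projective simplicial toric threefold. Write $D_v$ for the divisor class of a primitive ray generator $v\in\mathbb Z^3$.

The group $\operatorname{Cl}(V)$ is generated by the $D_v$, with relations $\sum_v\langle m,v\rangle D_v=0$ for $m\in\mathbb Z^3$. The ring $H^*(V;\mathbb Q)$ is generated by $H^2(V;\mathbb Q)=\operatorname{Cl}(V)\otimes\mathbb Q$, subject to the Stanley–Reisner relations. We identify top-degree classes with their integrals. For a maximal cone $\langle v_1,v_2,v_3\rangle$, the product $D_{v_1}D_{v_2}D_{v_3}$ is the reciprocal of the *index* $|\det(v_1,v_2,v_3)|$. Put
$$p(V)=\sum_v D_v^2.$$
If $V$ is smooth, then $\operatorname{Cl}(V)=H^2(V)$ generates the torsion-free ring $H^*(V)$. In that case $p(V)=p_1(V)$ and $\sum_vD_v=c_1(V)$.

Say that a cone $\sigma=\langle v_1,v_2,v_3\rangle$ has *type* $(w_0;w_1,w_2,w_3)$ if its index is $w_0$, the integers $w_1,w_2,w_3$ are prime to $w_0$, and
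$$v=(w_1v_1+w_2v_2+w_3v_3)/w_0\in\mathbb Z^3 .$$
The weights $w_1,w_2,w_3$ may be changed modulo $w_0$, or multiplied by a common unit modulo $w_0$. A choice of weights defines a surjection
$$\chi:\operatorname{Cl}(V)\to\mathbb Z/w_0$$
that sends $D_{v_i}$ to $w_i$ and all other toric divisors to $0$. It is well defined because $\sum w_i\langle m,v_i\rangle=w_0\langle m,v\rangle$. We call $\chi$ the *marking* of $\sigma$.

Suppose that $w_1,w_2,w_3$ are positive and pairwise coprime. Then $v$ is primitive. Indeed, if $v/j$ is integral, then $w_0v/j$ lies in the lattice spanned by the $v_i$, so $j$ divides $w_1,w_2,w_3$.

Star subdivision at $v$ gives a projective toric threefold $\widetilde V$ and a map $\pi:\widetilde V\to V$. We call this the *blow-up of type* $(w_0;w_1,w_2,w_3)$. Let $E$ be its exceptional divisor. Define $t:\operatorname{Cl}(\widetilde V)\to\mathbb Z$ by
$$t(E)=w_0,\qquad t(D_{v_i})=-w_i,$$
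and by $t=0$ on the other toric divisors. This homomorphism is well defined and surjective.

The new cone $\langle v,v_2,v_3\rangle$ has type $(w_1;-w_0,w_2,w_3)$ and marking $-t \bmod w_1$. The other two new cones are described in the same way. The markings of unchanged cones are composed with $\pi_*$.

**Lemma 2.1.** *The map $(\pi_*,t)$ identifies $\operatorname{Cl}(\widetilde V)$ with*
$$\{(\alpha,t)\in\operatorname{Cl}(V)\oplus\mathbb Z:\ t\equiv-\chi(\alpha)\pmod{w_0}\}.$$
*Put $N=w_0w_1w_2w_3$ and $S=w_0^2+w_1^2+w_2^2+w_3^2$. For $\xi=(\alpha,t)$,*
$$\xi^3=\alpha^3+t^3/N,\qquad p(\widetilde V)\,\xi=p(V)\,\alpha+St/N.$$

*Proof.* The congruence holds on the toric divisors. The map $\pi_*$ is onto with kernel $\mathbb ZE$, and $t(E)=w_0$. This proves the first assertion.

We have $\pi^*D_{v_i}=D_{v_i}+(w_i/w_0)E$, and the other toric divisors pull back to themselves. Hence $t\pi^*=0$ and $\xi=\pi^*\alpha+(t/w_0)E$.

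Since $E$ maps to a point, $E\cdot\pi^*\alpha=0$ for every $\alpha$. Therefore
$$\frac1{w_3}=ED_{v_1}D_{v_2}=\frac{w_1w_2}{w_0^2}E^3,\qquad p(\widetilde V)=\pi^*p(V)+\frac{S}{w_0^2}E^2 .$$
Thus $E^3=w_0^3/N$, and both formulas follow. ∎

Call a type *terminal* if two of its weights sum to zero modulo the index $w$. For $w>1$, we can reorder and normalize it to $(w;1,j,w-j)$ with $0<j<w$. The blow-up of this type produces terminal cones of indices $1$, $j$ and $w-j$. By induction, a terminal cone of index $w$ is resolved by $w-1$ blow-ups. This is the classical economic resolution.

## 3. The orbifold

Fix $\beta\in\{3,7\}$, and put $d=4\beta+1$ and $\kappa=(3\beta+1)/2$. Let $a,b,c$ be the standard basis of $\mathbb Z^3$, and let
$$a'=(-1,2\beta,0),\qquad b'=(2,-d,-8),\qquad c'=(1,-\beta,-2).$$
Consider the polyhedron of points $m\in\mathbb R^3_{\ge0}$ with
$$\langle m,a'\rangle\ge-2,\qquad \langle m,b'\rangle\ge-(20\beta+9),\qquad \langle m,c'\rangle\ge-(5\beta+1).$$
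Each point in the following table satisfies the three inequalities named in its row with equality, and the other three strictly.

| cone | vertex | index |
|---|---|---|
| $\langle a,b,c\rangle$ | $(0,0,0)$ | $1$ |
| $\langle a',b,c\rangle$ | $(2,0,0)$ | $1$ |
| $\langle a',b',c\rangle$ | $(2+2\beta(20\beta+13),\,20\beta+13,\,0)$ | $1$ |
| $\sigma_0=\langle a,b,c'\rangle$ | $(0,0,(5\beta+1)/2)$ | $2$ |
| $\sigma_1=\langle a',b,c'\rangle$ | $(2,0,(5\beta+3)/2)$ | $2$ |
| $\sigma_2=\langle a,b',c'\rangle$ | $(0,5,1/2)$ | $2$ |
| $\sigma_3=\langle a,b',c\rangle$ | $(0,5+4/d,0)$ | $d$ |
| $\sigma_4=\langle a',b',c'\rangle$ | $(2+2\beta/d,\,1/d,\,(5\beta+3+\beta/d)/2)$ | $2d$ |

These points are therefore simple vertices, and the three edges at each of them lead to other points of the list. Since the graph of the polyhedron is connected, the polyhedron is a combinatorial cube. Let $Y$ be the projective toric variety of its normal fan.

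The group $L=\operatorname{Cl}(Y)$ is free with basis
$$x=D_{a'},\qquad y=D_{b'},\qquad z=D_{c'}+2y.$$
Put $e=2x-z$. The linear relations give
$$\begin{aligned}
D_a&=(e-z)/2,& D_b&=(2\beta+1)y-\beta e,& D_c&=2z+4y,\\
D_{a'}&=(e+z)/2,& D_{b'}&=y,& D_{c'}&=z-2y.
\end{aligned}\tag{1}$$
The Stanley–Reisner relations $D_aD_{a'}=D_bD_{b'}=D_cD_{c'}=0$ become
$$e^2=z^2=4y^2,\qquad \beta\,ey=(2\beta+1)y^2.\tag{2}$$

Let $U=\mathbb Qe\oplus\mathbb Qy$ and $\Lambda=U\cap L=\mathbb Ze\oplus\mathbb Zy$. Define a symmetric bilinear form $B$ on $U$, of determinant $-d$, by
$$B(e,e)=4\beta,\qquad B(e,y)=2\beta+1,\qquad B(y,y)=\beta .$$

Computing $e^2y$ in two ways from (2) gives $y^3=0$. It follows that all triple products of elements of $U$ vanish, and that $z^2U=0$. The equation $D_{a'}D_{b'}D_c=1$ then gives $zy^2=\beta/d$. Hence $zvv'=B(v,v')/d$ for $v,v'\in U$, and
$$(\zeta z+v)^3=\frac{\zeta}{d}\bigl(4\beta\zeta^2+3B(v,v)\bigr)\qquad(\zeta\in\mathbb Q,\ v\in U).\tag{3}$$

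Summing the squares in (1) and using (2), we obtain $p(Y)=(11-\beta)z^2+12zy$. So the functional $P(\alpha)=p(Y)\alpha$ is
$$P(\zeta z+v)=\frac{4\beta(11-\beta)\zeta+12B(y,v)}{d}.\tag{4}$$

The singular cones have the following types and markings.

| cone | type | $\bigl(\chi_i(x),\chi_i(y),\chi_i(z)\bigr)$ |
|---|---|---|
| $\sigma_0$ | $(2;1,1,1)$ | $(0,0,1)\bmod2$ |
| $\sigma_1$ | $(2;1,1,1)$ | $(1,0,1)\bmod2$ |
| $\sigma_2$ | $(2;1,1,1)$ | $(0,1,1)\bmod2$ |
| $\sigma_3$ | $(d;\beta,\kappa,1)$ | $(0,\kappa,2\kappa)\bmod d$ |
| $\sigma_4$ | $(2d;2\beta+1,\beta,1)$ | $(2\beta+1,\beta,2\beta+1)\bmod 2d$ |

For the last two rows, note that $\beta a+\kappa b'+c=d\,(1,-\kappa,-3)$ and $(2\beta+1)a'+\beta b'+c'=2d\,(0,0,-1)$. The last row also shows that
$$\chi_4(v)=B(y,v)\bmod 2d\qquad(v\in\Lambda).\tag{5}$$

Let $\mathcal A$ be the group of automorphisms of $L$ that preserve the cubic form (3).

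**Lemma 3.1.** *The group $\mathcal A$ consists of the automorphisms of $L$ that fix $z$ and restrict to isometries of $(U,B)$. If $\psi\in\mathcal A$ and $P\psi=P$, then $\psi=1$.*

*Proof.* The quadratic factor of (3) is nondegenerate in three variables, hence irreducible. So $\psi\in\mathcal A$ preserves $U$ and preserves this factor up to a scalar. It therefore preserves the line $\mathbb Qz$, which is orthogonal to $U$ for this factor. Since $z^3\ne0$, it fixes $z$, and then it preserves $B$. The converse is clear.

If $P\psi=P$, then $\psi y=y$ by (4). The only nontrivial isometry of $U$ fixing $y$ sends $e$ to $-e+\frac{4\beta+2}{\beta}y$. This vector does not lie in $L$. ∎

Next define a vector $r\in\Lambda$ and a functional $\varphi$ on $L_{\mathbb Q}$ as follows.

| $\beta$ | $r$ | $\varphi(e)$ | $\varphi(y)$ | $\varphi(z)$ |
|---|---|---|---|---|
| $3$ | $-7e+25y$ | $7$ | $2$ | $0$ |
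| $7$ | $43e-59y$ | $11$ | $8$ | $0$ |

In both cases $\varphi(r)=1$, and $B(r,v)=d\,\varphi(v)$ for $v\in U$. Put
$$g(\alpha)=\alpha-2\varphi(\alpha)\,r.$$

**Lemma 3.2.** *The map $g$ is an involution in $\mathcal A$ of determinant $-1$. Composition with $g$ exchanges $\chi_0$ and $\chi_1$ and fixes $\chi_2,\chi_3,\chi_4$. Moreover,*
$$Pg-P=-24\,\varphi(y)\,\varphi.\tag{6}$$

*Proof.* The map $g$ fixes $z$ and acts on $U$ as the orthogonal reflection in $r$. The functional $2\varphi$ is integral on $L$, since $2\varphi(x)=\varphi(e)$. Hence $g\in\mathcal A$.

Modulo $2$ we have $2\varphi=\chi_0+\chi_1$, while $\chi_0(r)=\chi_1(r)=1$ and $\chi_2(r)=0$. Next, $\chi_3(r)$ is $39\kappa\bmod13$ or $-145\kappa\bmod29$, so it is zero. By (5), $\chi_4(r)=d\,\varphi(y)\bmod2d$, which is also zero. This proves the statements about markings. Formula (6) follows from (4). ∎

## 4. The threefolds

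Resolve $Y$ by the following blow-ups, making all choices once and for all.

* Blow up each of $\sigma_0,\sigma_1,\sigma_2$ with type $(2;1,1,1)$.
* Blow up $\sigma_3$ with type $(d;\beta,\kappa,1)$. Since $d=4\beta+1=\beta+2\kappa$, the new singular cones have the terminal types $(\beta;-1,\kappa,1)$ and $(\kappa;\beta,-\beta,1)$. Resolve them as in §2.
* Blow up $\sigma_4$ with type $(2d;2\beta+1,\beta,1)$. The new singular cones have types $(2\beta+1;2,\beta,1)$ and $(\beta;1,\beta-2,1)$.
  * Blowing up the first leaves the terminal types $(2;1,1,1)$ and $(\beta;2,-1,1)$. Resolve these as in §2.
  * Resolve the second by successive blow-ups of types $(j;1,j-2,1)$, for $j=\beta,\beta-2,\dots,3$.

These three steps use $3$, $(5\beta-1)/2$ and $(3\beta+3)/2$ blow-ups. The result is a smooth projective toric threefold $W$ of Picard number $4\beta+7$.

**Definition.** For $i=0,1$, construct $X_i$ in the same way as $W$, with one change: resolve $\sigma_i$ by a blow-up of type $(2;1,3,1)$, followed by one of type $(3;1,1,1)$.

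Equivalently, $X_i$ is the ordinary blow-up of $W$ along an invariant line in the exceptional plane over $\sigma_i$. It is a smooth projective toric threefold of Picard number $4\beta+8$. The pair $X_0,X_1$ will prove Theorem A(i) for $\beta=3$, and Theorem A(ii) for $\beta=7$.

Let $X$ be one of $W,X_0,X_1$, and number its blow-ups $j=1,\dots,q$. Repeated use of Lemma 2.1 identifies $H^2(X)$ with the subgroup of elements
$$\xi=(\alpha,t_1,\dots,t_q)\in L\oplus\mathbb Z^q$$
that satisfy one congruence for each $j$, modulo the index of the cone being subdivided:

* If blow-up $j$ subdivides $\sigma_i$ itself, then $t_j\equiv-\chi_i(\alpha)$.
* If it subdivides a cone created by blow-up $j'$, then $t_j\equiv u_jt_{j'}$. Here $u_j$ is a unit that depends only on the chosen weights.

With $N_j$ and $S_j$ as in Lemma 2.1, we have
$$\xi^3=\alpha^3+\sum_j\frac{t_j^3}{N_j},\qquad p_1(X)\,\xi=P(\alpha)+\sum_j\frac{S_jt_j}{N_j}.\tag{7}$$

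The projections $\alpha:H^2(X)\to L$ and $t_j:H^2(X)\to\mathbb Z$ are onto. Put $K_j=\alpha(\ker t_j)$. Then
$$K_j\supseteq\ker\chi_i\ \text{ if $j$ lies over }\sigma_i,\quad\text{with equality if $j$ subdivides $\sigma_i$ itself.}\tag{8}$$
Indeed, when $\chi_i(\alpha)=0$ we may set all coordinates over $\sigma_i$ to zero and solve the other congruences in order. The equality follows from the congruence $t_j\equiv-\chi_i(\alpha)$.

Call a graded ring isomorphism *oriented* if it preserves the integral on $H^6$. Any other isomorphism becomes oriented after composition with the automorphism that acts by $(-1)^i$ on $H^{2i}$. This automorphism fixes $p_1$. By Poincaré duality, oriented isomorphisms are the same as isomorphisms of $H^2$ that preserve the cubic form.

**Proposition 4.1.** *There is an oriented isomorphism $\Gamma:H^*(X_0)\to H^*(X_1)$. If $\beta=7$, then $\Gamma p_1(X_0)\equiv p_1(X_1)\pmod{48}$.*

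*Proof.* Let $\Gamma$ apply $g$ to $\alpha$, exchange the $t$-coordinates over $\sigma_0$ with those over $\sigma_1$, and keep the other coordinates. By Lemma 3.2, it carries the congruences for $X_0$ to those for $X_1$. By (7), it preserves the cubic form.

If $\beta=7$, then (6) and (7) give
$$p_1(X_1)\,\Gamma\xi-p_1(X_0)\,\xi=-192\,\varphi(\alpha)\in96\mathbb Z$$
for every $\xi\in H^2(X_0)$. The congruence follows by Poincaré duality. ∎

## 5. No isomorphism preserves the Pontryagin class

**Lemma 5.1.** *Let $X,X'\in\{W,X_0,X_1\}$, and let $\Psi:H^*(X)\to H^*(X')$ be an oriented isomorphism. Use primes for the data of $X'$. There are $\psi\in\mathcal A$ and a bijection $\tau$ between the sets of blow-ups such that*
$$\alpha'\Psi=\psi\alpha,\qquad t'_{\tau(j)}\Psi=t_j,\qquad N'_{\tau(j)}=N_j,\qquad K'_{\tau(j)}=\psi(K_j).$$
*If $\Psi$ preserves $p_1$, then $\psi=1$.*

*Proof.* For $\xi\in H^2(X;\mathbb Q)=L_{\mathbb Q}\oplus\mathbb Q^q$, consider the bilinear form $(\eta,\eta')\mapsto\xi\eta\eta'$. By (7), its rank is the number of nonzero $t_j$ plus the rank of the form that $\alpha$ defines on $L_{\mathbb Q}$.

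The latter rank is at least two whenever $\alpha=\zeta z+v\neq0$. If $\zeta\ne0$, the form is nondegenerate on $U$. If $\zeta=0$, it vanishes on $U\times U$ and pairs $z$ nontrivially with $U$.

So the classes of rank one are exactly the nonzero points of the $q$ coordinate axes of $\mathbb Q^q$. Hence $\Psi$ carries axes to axes, by some bijection $\tau$. The annihilator of the $j$th axis is $\{t_j=0\}$, and the common annihilator of all the axes is $L_{\mathbb Q}$. Thus $\Psi$ restricts to an automorphism $\psi$ of $L_{\mathbb Q}$, and $\alpha'\Psi=\psi\alpha$.

Because the projections to $L$ and $\mathbb Z$ are onto, $\psi(L)=L$ and $t'_{\tau(j)}\Psi=\pm t_j$. Comparing cubic forms shows that $\psi\in\mathcal A$, that all signs are positive, and that $N'_{\tau(j)}=N_j$. The formula for $K'_{\tau(j)}$ follows.

If $\Psi$ preserves $p_1$, evaluating (7) on $L_{\mathbb Q}$ gives $P\psi=P$. Then $\psi=1$ by Lemma 3.1. ∎

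**Proposition 5.2.** *Every oriented isomorphism $\Psi:H^*(X_0)\to H^*(X_1)$ satisfies $\psi(\ker\chi_1)\ne\ker\chi_1$. Consequently, no ring isomorphism preserves $p_1$, and $X_0$ and $X_1$ are not homeomorphic.*

*Proof.* Let $j$ be the single blow-up of $X_0$ over $\sigma_1$. It has $N_j=2$ and $K_j=\ker\chi_1$.

Suppose that $\psi$ preserves $\ker\chi_1$. If $\tau(j)$ lies over $\sigma_i$, then (8) gives $\ker\chi_i\subseteq\ker\chi_1$. This forces $i=1$, because $\chi_3$ has odd order and the reductions of $\chi_0,\chi_2,\chi_4$ modulo $2$ differ from $\chi_1$. But the blow-ups of $X_1$ over $\sigma_1$ have $N=6$ and $N=3$. This contradicts Lemma 5.1.

In particular $\psi\ne1$, so $\Psi$ does not preserve $p_1$. Homeomorphisms preserve rational Pontryagin classes [N], and the cohomology here is torsion-free. Hence there is no homeomorphism. ∎

## 6. Homotopy types and the proof of Theorem A

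### 6.1. The case $\beta=3$

We use the following consequence of Rokhlin's theorem. It is also the obstruction used in [FGIL, §2].

**Lemma 6.1.** *Let $M$ be a closed oriented smooth $6$-manifold. Suppose that two complex line bundles on $M$, with first Chern classes $\xi$ and $\eta$, have continuous sections with no common zero. If $\xi+\eta\equiv w_2(M)\pmod 2$, then*
$$p_1(M)\,\xi\equiv\xi^3\pmod{48}.$$

*Proof.* Perturb the first section to be smooth and transverse to zero, keeping its zero set $F$ disjoint from that of the second. Then $\eta|_F=0$, so $w_2(F)=(w_2(M)+\xi)|_F=0$. By Rokhlin's theorem, $16$ divides $\operatorname{sign}F$. By the signature theorem, $3\operatorname{sign}F=(p_1(M)-\xi^2)\xi$. ∎

**Lemma 6.2.** *The threefold $X_0$ carries a pair as in Lemma 6.1 with $\alpha(\xi)=x$.*

*Proof.* Let $m=(0,1,1)$, and let $R$ be the set of ray generators $v$ of $X_0$ with $\langle m,v\rangle$ even. Since $\sum_v\langle m,v\rangle D_v=0$, we have $w_2\equiv\sum_{v\in R}D_v\pmod2$. The set $R$ contains $a$ and $a'$, and none of $b,c,b',c'$.

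Every new ray lies in the interior of a maximal cone of $Y$. So the cycle $b,c,b',c'$ survives in the simplicial sphere of $X_0$ and separates $a$ from $a'$.

Let $\xi$ be the sum of the $D_v$ with $v\in R$ on the side of $a'$. Let $\eta$ be the corresponding sum on the side of $a$. These two divisors are disjoint, so their defining sections have no common zero. Finally, $\alpha(\xi)=D_{a'}=x$. ∎

For $\beta=3$, define $J:U\to U$ by
$$Je=-7e+12y,\qquad Jy=-3e+7y.$$
Then $J^2=13$, and the form $B(Jv,v')$ is alternating. An isometry of determinant $1$ preserves this alternating form, so it commutes with $J$. Hence the isometries of $U$ of determinant $1$ are the maps $\lambda+\mu J$ with $\lambda,\mu\in\mathbb Q$ and $\lambda^2-13\mu^2=1$.

**Lemma 6.3.** *Let $\beta=3$. If $\rho\in\mathcal A$ has determinant $1$ and $\chi_4\rho=\chi_4$, then $(\rho-1)L\subseteq4\Lambda$.*

*Proof.* Write $\rho|_U=\lambda+\mu J$. Since $\rho$ preserves $\Lambda$, the numbers $\lambda\pm7\mu$ and $3\mu$ are integers. So $\lambda,\mu\in\mathbb Z$. Reducing $\lambda^2-13\mu^2=1$ modulo $8$ shows that $\lambda$ is odd and $4\mid\mu$.

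By (5), the equation $\chi_4(\rho y)=\chi_4(y)$ reads $3\lambda\equiv3\pmod{26}$. So $\lambda\equiv1\pmod{13}$. Next,
$$\rho x-x=\tfrac{\lambda-1}{2}\,e+\tfrac\mu2\,Je .$$
Applying $\chi_4$ and reducing modulo $2$ gives $\lambda\equiv1\pmod4$.

Thus $A=(\lambda+1)/2$ is odd, $13\mid A-1$, and $A(A-1)=13(\mu/2)^2$. Since $A$ and $A-1$ are coprime,
$$A=\epsilon i^2,\qquad A-1=13\epsilon j^2,$$
with $\epsilon=\pm1$, $i$ odd and $j$ even. Reduction modulo $4$ gives $\epsilon=1$. Then $13j^2=i^2-1\equiv0\pmod8$, so $4\mid j$.

Hence $\mu=\pm2ij$ and $\lambda-1=26j^2$ are divisible by $8$, and $(\rho-1)\Lambda\subseteq8\Lambda$. The lemma follows because $\rho z=z$ and $x=(e+z)/2$. ∎

*Proof of Theorem A(i).* By Propositions 4.1 and 5.2, it remains to exclude a homotopy equivalence $f:X_1\to X_0$. Suppose that $f$ exists. Let $\Psi$ be the oriented isomorphism equal to $\pm f^*$ on $H^2$, and let $\psi$ and $\tau$ be as in Lemma 5.1.

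Take $\xi$ from Lemma 6.2. Homotopy equivalences preserve $w_2$, so Lemma 6.1 applies both to the pair on $X_0$ and to its pullback to $X_1$. The congruence in that lemma is unaffected by the sign of $\xi$. Since $(\Psi\xi)^3=\xi^3$, we get
$$p_1(X_1)\,\Psi\xi\equiv p_1(X_0)\,\xi\pmod{48}.\tag{9}$$

Up to the order of the weights, the blow-ups used for $\beta=3$ are the following.

| type | $N$ | $S$ |
|---|---|---|
| $(2;1,1,1)$ | $2$ | $7$ |
| $(3;1,1,1)$ | $3$ | $12$ |
| $(2;1,1,3)$ and $(3;1,1,2)$ | $6$ | $15$ |
| $(5;1,2,3)$ | $30$ | $39$ |
| $(7;1,2,3)$ | $42$ | $63$ |
| $(13;1,3,5)$ | $195$ | $204$ |
| $(26;1,3,7)$ | $546$ | $735$ |

In this list $N$ determines $S$. So when (7) is substituted into (9), the exceptional terms cancel, leaving
$$P(\psi x)-P(x)\in48\mathbb Z.\tag{10}$$

Only the blow-up of $\sigma_4$ itself has $N=546$. By Lemma 5.1 and (8), $\psi$ preserves $\ker\chi_4$. It also fixes $z$, and $\chi_4(z)=7$ generates $\mathbb Z/26$. Hence $\chi_4\psi=\chi_4$.

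If $\det\psi=1$, then Lemma 6.3 gives $\chi_1\psi=\chi_1$, contrary to Proposition 5.2. So $\psi=g\rho$, where $\rho$ satisfies the hypotheses of Lemma 6.3. Write $\rho x=x+4v$ with $v\in\Lambda$. By (4) and (6),
$$P(\psi x)-P(x)=-48\,\varphi(x+4v)+4P(v)=-168-192\,\varphi(v)+\tfrac{48}{13}B(y,v).$$
Both $\varphi(v)$ and $B(y,v)$ are integers. Thirteen times the right side is therefore congruent to $8$ modulo $16$. This contradicts (10). ∎

### 6.2. The case $\beta=7$

We use the classification theorem of Wall and Jupp [W, J] in the following form. Let two closed, oriented, simply connected smooth $6$-manifolds have torsion-free cohomology and $H^3=0$. If some oriented ring isomorphism between their cohomology rings preserves $w_2$ and $p_1$, then there is an orientation-preserving diffeomorphism between them.

The next statement is a standard consequence of this theorem and simply connected surgery. We include a proof because §7 needs its last clause.

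**Proposition 6.4.** *Let $X,X'$ be smooth projective toric threefolds. Let $\Psi:H^*(X)\to H^*(X')$ be an oriented isomorphism with $\Psi p_1(X)\equiv p_1(X')\pmod{48}$. Then there is an orientation-preserving homotopy equivalence $f:X'\to X$ such that $f^*\Psi^{-1}$ fixes $p_1(X')$.*

*Proof.* Write $\Psi^{-1}p_1(X')=p_1(X)+48\omega$ with $\omega\in H^4(X)$. Recall that $\pi_5(G/O)=0$ and $\pi_4(G/O)=\mathbb Z$. A generator of $\pi_4(G/O)$ maps to $24$ times a generator of $\pi_4(BO)$, so its bundle has $p_1=\pm48$; see [MM].

The space $X$ is homotopy equivalent to a complex with only even-dimensional cells. Define a map from the $4$-skeleton to $G/O$ that is constant on the $2$-skeleton and is given by $\omega$ on the $4$-cells. It extends over $X$ because $\pi_5(G/O)=0$. With the appropriate choice of sign, it determines a degree one normal map $h:M\to X$ with
$$p_1(M)=h^*\bigl(p_1(X)+48\omega\bigr).$$

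The only surgery obstruction is the Kervaire invariant [B]. If it is nonzero, take the connected sum with $S^3\times S^3$, framed with Kervaire invariant one. After surgery, $h$ is a homotopy equivalence of smooth manifolds, and the formula for $p_1(M)$ still holds.

The oriented isomorphism $h^*\Psi^{-1}:H^*(X')\to H^*(M)$ preserves $p_1$. It also preserves $w_2$. Indeed, the rings are generated in degree two, so $w_2$ is determined by Wu's formula $w_2\xi\eta\equiv\xi^2\eta+\xi\eta^2\pmod2$.

By the Wall–Jupp theorem there is an orientation-preserving diffeomorphism $\theta:X'\to M$. For $f=h\theta$ we have $f^*\Psi^{-1}p_1(X')=\theta^*p_1(M)=p_1(X')$. ∎

*Proof of Theorem A(ii).* For $\beta=7$, Propositions 4.1 and 6.4 show that $X_0$ and $X_1$ are homotopy equivalent. Proposition 5.2 gives the remaining assertions. ∎

## 7. Proof of Theorem B

Take $\beta=3$ and put $s=n-3\ge1$.

**Construction.** We have $649^2-13\cdot180^2=1$. Extend the isometry $649+180J$ of $U$ by fixing $z$. The extension has determinant $1$, preserves $\Lambda$, and sends $x$ to $x+324e+90Je$. It is therefore an element of $\mathcal A$, and it has infinite order.

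Let $\gamma$ be a positive power of this element that acts trivially on $L/624L$, where $624=13\cdot48$. Then $\gamma$ fixes all five markings. So for every $k\in\mathbb Z$,
$$\Gamma_k(\alpha,t_1,\dots,t_q)=(\gamma^k\alpha,t_1,\dots,t_q)$$
defines an oriented automorphism of $H^*(W)$.

Put $\alpha_k=26(z+\gamma^ky)$. All markings vanish on $\alpha_k$, so we may regard it as the class $(\alpha_k,0,\dots,0)\in H^2(W)$. Let $\mathcal L_k$ be the line bundle with this first Chern class, and let
$$M_k=\mathbb P(\mathcal L_k\oplus\mathcal O^{\oplus s})$$
be the bundle of lines over $W$. It is a smooth projective toric $n$-fold. Its simplicial complex is the join of that of $W$ with $\partial\Delta^s$, which does not depend on $k$.

**The $M_k$ are homotopy equivalent.** By (4), the values of $13P$ on $x,y,z$ are the integers $90,36,96$. Hence $P\gamma^k-P$ takes values in $48\mathbb Z$ on $L$. By (7), $\Gamma_k$ preserves $p_1(W)$ modulo $48$.

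Proposition 6.4 gives an orientation-preserving homotopy equivalence $f_k:W\to W$ such that $f_k^*\Gamma_k^{-1}$ fixes $p_1(W)$. By Lemma 5.1, $f_k^*\Gamma_k^{-1}$ is the identity on $L_{\mathbb Q}$. So $f_k^*\alpha_0=\alpha_k$. As a topological bundle, $M_k$ is therefore the pullback of $M_0$ along the homotopy equivalence $f_k$. Hence $M_k\simeq M_0$.

**Their Pontryagin classes differ.** The projective bundle formula gives
$$H^*(M_k)=H^*(W)[h]\big/\bigl(h^s(h+\alpha_k)\bigr),\qquad p_1(M_k)=p_1(W)+sh^2+(h+\alpha_k)^2 .$$
In terms of $u_k=h+\alpha_k/(s+1)$, the relation and the Pontryagin class are
$$u_k^{s+1}-\frac{s}{2(s+1)}\,\alpha_k^2\,u_k^{s-1}+(\text{lower powers of }u_k)=0,\tag{11}$$
$$p_1(M_k)=p_1(W)+(s+1)u_k^2+\frac{s}{s+1}\,\alpha_k^2.\tag{12}$$

We claim that $H^2(W;\mathbb Q)$ is the span of those classes in $H^2(M_k;\mathbb Q)$ whose annihilator in $H^2(M_k;\mathbb Q)$ has dimension at least two. The classes in $L_{\mathbb Q}$ and those on the coordinate axes have this property, and they span $H^2(W;\mathbb Q)$.

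Conversely, suppose that $(\lambda u_k+\eta)(\mu u_k+\eta')=0$, where $\lambda\ne0$ and $\eta,\eta'\in H^2(W;\mathbb Q)$. In the basis $1,u_k,\dots,u_k^s$, the coefficient of $u_k$ in this product is $\lambda\eta'+\mu\eta$. This holds also for $s=1$, since then $u_k^2=\alpha_k^2/4$. So $\mu$ determines $\eta'$, and the annihilator of $\lambda u_k+\eta$ has dimension at most one. This proves the claim.

Now let $\Phi:H^*(M_k)\to H^*(M_l)$ be an isomorphism preserving $p_1$. By the claim, it restricts to an automorphism $\Psi$ of $H^*(W)$. After composing with the sign automorphism if necessary, we may assume that $\Psi$ is oriented.

We have $\Phi(u_k)=\pm u_l+\eta$ for some $\eta\in H^2(W;\mathbb Q)$. Applying $\Phi$ to (11) gives a polynomial relation of degree $s+1$ for $u_l$, with leading coefficient $\pm1$. Up to sign it must be the relation (11) for $l$. The coefficients of $u_l^s$ give $\eta=0$. The coefficients of $u_l^{s-1}$ then give $\Psi(\alpha_k^2)=\alpha_l^2$.

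By (12), $\Psi$ preserves $p_1(W)$. By Lemma 5.1, it is the identity on $L_{\mathbb Q}$. Thus $\alpha_k^2=\alpha_l^2$. For $v\in U$, formula (3) gives
$$\alpha_k^2\,v=104\,B(\gamma^ky,v),$$
so $\gamma^ky=\gamma^ly$. An isometry of $U$ of determinant $1$ that fixes $y$ is the identity. Hence $\gamma^{k-l}=1$, and $k=l$.

By Novikov's theorem [N], the $M_k$ are pairwise non-homeomorphic. ∎

## Appendix. The fans of Theorem A(i)

Start with the octahedral fan whose pairs of opposite rays are
$$(1,0,0),\,(-1,6,0);\qquad(0,1,0),\,(2,-13,-8);\qquad(0,0,1),\,(1,-3,-2).$$
To obtain $W$, perform star subdivisions at the following vectors, in order.

* Over $\sigma_0,\sigma_1,\sigma_2$: $(1,-1,-1)$, $(0,2,-1)$, $(2,-8,-5)$.
* Over $\sigma_3$: $(1,-5,-3)$, $(1,-6,-3)$, $(2,-12,-7)$, $(1,-2,-1)$, $(1,-4,-2)$, $(1,-3,-1)$, $(1,-1,0)$.
* Over $\sigma_4$: $(0,0,-1)$, $(0,1,-1)$, $(1,-6,-4)$, $(2,-11,-7)$, $(1,-4,-3)$, $(1,-5,-4)$.

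One further star subdivision at $(1,0,-1)$ gives $X_0$. Subdividing instead at $(0,3,-1)$ gives $X_1$.

## References

[B] W. Browder, *Surgery on simply-connected manifolds*, Springer, 1972.

[BBCG] A. Bahri, M. Bendersky, F. R. Cohen and S. Gitler, *The polyhedral product functor: a method of decomposition for moment-angle complexes, arrangements and related spaces*, Adv. Math. 225 (2010), 1634–1668. Section numbers refer to the arXiv version.

[BEMPP] V. Buchstaber, N. Erokhovets, M. Masuda, T. Panov and S. Park, *Cohomological rigidity of manifolds defined by right-angled 3-dimensional polytopes*, arXiv:1610.07575.

[C] S. Choi, *Cohomological rigidity of smooth toric Fano fourfolds*, arXiv:2608.17233.

[CHJ] S. Choi, T. Hwang and H. Jang, *Strong cohomological rigidity of Bott manifolds*, Adv. Math. (2025).

[CLS] D. Cox, J. Little and H. Schenck, *Toric varieties*, Grad. Stud. Math. 124, Amer. Math. Soc., 2011.

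[FGIL] X. Fu, T. Gong, S. O. Ivanov and Y. Li, *Cohomological non-rigidity of toric manifolds*, arXiv:2609.39707.

[H] S. Hasui, *On the cohomology equivalences between bundle-type quasitoric manifolds over a cube*, arXiv:1409.7980.

[HKM] A. Higashitani, K. Kurimoto and M. Masuda, *Cohomological rigidity for toric Fano manifolds of small dimensions or large Picard numbers*, Osaka J. Math. 59 (2022), 177–215.

[J] P. E. Jupp, *Classification of certain 6-manifolds*, Proc. Cambridge Philos. Soc. 73 (1973), 293–300.

[MM] I. Madsen and R. J. Milgram, *The classifying spaces for surgery and cobordism of manifolds*, Ann. of Math. Stud. 92, Princeton Univ. Press, 1979.

[MS] M. Masuda and D. Y. Suh, *Classification problems of toric manifolds via topology*, in Toric Topology, Contemp. Math. 460 (2008), 273–286; arXiv:0709.4579.

[N] S. P. Novikov, *Topological invariance of rational Pontrjagin classes*, Dokl. Akad. Nauk SSSR 163 (1965), 298–300.

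[W] C. T. C. Wall, *Classification problems in differential topology. V. On certain 6-manifolds*, Invent. Math. 1 (1966), 355–374.
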